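# Finite-time blow-up without symmetry for the fully parabolic Keller–Segel system in $\mathbb R^d$, $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that sufficiently negative free energy forces finite-time blow-up for the fully parabolic Keller–Segel system in $\mathbb R^d$, $d\ge 3$. No symmetry is assumed, and the mass and the relaxation time are arbitrary. For small relaxation time, the hypothesis under which Calvez, Corrias and Ebde proved concentration already implies finite-time blow-up. The main step is a sublinear energy–dissipation inequality for nonradial functions.

## 1. Introduction

Let $d\ge3$, $\varepsilon>0$ and $\alpha\ge0$. We consider
$$\partial_t n=\Delta n-\nabla\cdot(n\nabla c),\qquad \varepsilon\,\partial_t c=\Delta c+n-\alpha c\qquad\text{in }\mathbb R^d. \tag{KS}$$
The initial density $n_0\ge0$ is bounded, with mass $M\in(0,\infty)$ and finite second moment. We take $c_0\in L^{2d/(d-2)}$ with $\nabla c_0\in L^2\cap L^\infty$, and also $c_0\in L^2$ if $\alpha>0$. Put
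$$\mathcal E=\int\Big(n\log n-nc+\tfrac12|\nabla c|^2+\tfrac\alpha2c^2\Big),\qquad \mathcal D=\int\Big(n|\nabla(\log n-c)|^2+\varepsilon|\partial_tc|^2\Big),\qquad I=\int|x|^2n .$$

We use the standard local theory, obtained by contraction in Duhamel's formula. There is a unique maximal mild solution on an interval $[0,T_{\max})$. For $t>0$ it is smooth, $n$ is positive and bounded with mass $M$, $c\in L^{2d/(d-2)}$, and $\nabla c\in H^1$. If $T_{\max}<\infty$, then $\|n(t)\|_\infty$ is unbounded as $t\uparrow T_{\max}$. The functions $\mathcal E$ and $I$ are locally absolutely continuous, with
$$\mathcal E'=-\mathcal D,\qquad I'=-2\int x\cdot(\nabla n-n\nabla c),\qquad\text{so that } |I'|\le2\sqrt{I\mathcal D}. \tag{1.1}$$

### Previous results

Calvez, Corrias and Ebde [2, Theorem 1.2] take $\alpha=0$ and assume, for some $\gamma\in(0,1)$,
$$I(0)<K_2(d)\,e^{-\varepsilon^\gamma}M^{1+2/d}e^{-2\mathcal E(0)/(dM)},\qquad K_2(d)=\tfrac d{2\pi}e^{-d/(d-2)}. \tag{1.2}$$
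They conclude that $\sup_t\|n(t)\|_{d/2}\ge C(d)^{-1}\varepsilon^{\gamma-1}$, and they leave blow-up open.

Winkler proved finite-time blow-up for **radial** solutions of low energy in a ball [10], and for large sets of radial data in $\mathbb R^d$ [11]. Mizoguchi [8] and Lin and Zhang [6] gave radial criteria in a ball in terms of the energies of steady states. Without symmetry, Horstmann and Wang [5] obtained solutions in planar domains that become unbounded in finite or infinite time. To my knowledge, all previous finite-time blow-up criteria for (KS) with $\varepsilon>0$ require radial symmetry.

### New results

**Theorem 1.** There are $\theta=\theta(d)\in(0,1)$ and positive constants $Y_*,C$, depending only on $d,\varepsilon,\alpha,M$, such that
$$Y_0:=-\mathcal E(0)-\tfrac{dM}2\log(1+I(0))\ge Y_*\quad\Longrightarrow\quad T_{\max}\le C\,Y_0^{\,1-1/\theta}.$$
Data satisfying this condition are dense, for the $L^1\times H^1$ distance, among all data of mass $M$.

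**Theorem 2.** Let $\alpha=0$.

(a) For every $\varepsilon>0$ there is $K_*=K_*(d,\varepsilon)>0$ such that
$$I(0)<K_*M^{1+2/d}e^{-2\mathcal E(0)/(dM)}\quad\Longrightarrow\quad T_{\max}<\infty .$$

(b) There is $\varepsilon_0(d)>0$ such that, for $\varepsilon\le\varepsilon_0(d)$, one can take $K_*$ independent of $\varepsilon$ and strictly larger than $K_2(d)$. In particular, (1.2) then implies finite-time blow-up.

Both theorems rest on a functional inequality. Call a smooth pair $(n,c)$ *admissible* if $n$ is positive and bounded, $\int n=1$, $c\in L^{2d/(d-2)}$, $\nabla c\in H^1$, and $D<\infty$, where
$$f=\Delta c+n,\qquad g=\sqrt n\,\nabla(\log n-c),\qquad q=f^2+|g|^2,\qquad D=\int q .$$

**Theorem 3.** There are $\theta\in(0,1)$ and $C$, depending only on $d$, such that every admissible pair satisfies
$$\mathcal E^+:=\int\Big(n\log(1+n)-nc+\tfrac12|\nabla c|^2\Big)\ge-C(1+D)^\theta .$$

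We do not optimize $\theta$ or treat bounded domains. Blow-up is meant in $L^\infty$, and we make no claim about the $L^{d/2}$ norm at the blow-up time.

### Method

Deducing blow-up from a sublinear energy–dissipation inequality is Winkler's idea [10]. In the radial case he bounds $\int nc$ itself sublinearly. Without symmetry one should not expect this, because mass can concentrate along sets of codimension two with density $8\pi$. We show that a density above $8\pi$ occurs only at few points and scales. The entropy then cancels the leading part of the interaction energy.

The excess over $8\pi$ plays a similar role in the radial planar argument of Mizoguchi and Winkler, as refined in [7]. Identity (3.3) is a perturbed form of the Pohozaev identity for the Liouville equation used in [3, 4]. Lemma 5 is modelled on Allard's harmonic approximation [1]. The symmetrization (2.3) is classical for the parabolic–elliptic system.

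## 2. Notation and basic identities

Let $k=d-2$, $\sigma=|\mathbb S^{d-1}|$ and $E(x)=(k\sigma|x|^k)^{-1}$. In Sections 2–5, constants depend only on $d$. We write $n(A)=\int_An$ and $P[\nu]=\int\nu\,E*\nu$. For $0\le\nu\in L^1\cap L^\infty$ and $\varphi\in\dot H^1$,
$$\int\nu|\varphi|\le P[\nu]^{1/2}\|\nabla\varphi\|_2. \tag{2.1}$$

For an admissible pair put
$$U=E*n,\qquad w=c-U,\qquad P=P[n],\qquad H=\int n\log(1+n).$$
Then $\|\nabla^2w\|_2=\|f\|_2$ and
$$\mathcal E^+=H-\tfrac12P+\tfrac12\|\nabla w\|_2^2. \tag{2.2}$$

**Virial inequality.** For a bounded Lipschitz vector field $X$, symmetrization gives
$$-\int\nu\,X\cdot\nabla E*\nu=\frac1{2\sigma}\iint\nu(x)\nu(x')\frac{(X(x)-X(x'))\cdot(x-x')}{|x-x'|^d}. \tag{2.3}$$
The field $X_R(x)=x\min(1,R/|x|)$ is monotone and $\operatorname{div}X_R\le d$. Testing $\sqrt n\,g=\nabla n-n\nabla U-n\nabla w$ with it gives
$$-\int\sqrt n\,g\cdot X_R\le d-\tfrac k2P[n1_{B_R}]+R\sqrt P\,\|f\|_2. \tag{2.4}$$
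Hence, for a ball with any centre,
$$P[n1_{B_R}]\le C\big(1+R\sqrt D+R\sqrt{DP}\big). \tag{2.5}$$

**Local quantities.** The rest of this section applies to any smooth $n>0$ and $c$. A direct computation gives
$$\operatorname{div}S=F,\qquad S=\nabla c\otimes\nabla c-\big(\tfrac12|\nabla c|^2-n\big)\mathrm{Id},\qquad F=f\nabla c+\sqrt n\,g. \tag{2.6}$$
Define
$$\Theta(x,r)=\frac{n(B_r(x))}{\sigma r^k},\qquad G(x,r)=r^{-k}\!\int_{B_r(x)}\!|\nabla c|^2,\qquad Q(x,r)=r^{4-d}\!\int_{B_r(x)}\!q .$$
Let $V(x,r)$ and $v(x,r)$ be the means of $((x'-x)\cdot\nabla c(x'))^2$ over $x'\in B_r(x)$ and $x'\in\partial B_r(x)$, respectively. Put
$$W=G/(2\sigma)-\Theta,\qquad N=V+\Theta .$$
These quantities are invariant under the rescaling $(n,c)\mapsto(r^2n(x_0+r\,\cdot),\,c(x_0+r\,\cdot))$. Density $8\pi$ on a $k$-plane corresponds to $\Theta=4$.

We have
$$C^{-1}\Theta(x,r)^2\le r^{-k}P[n1_{B_r(x)}]\le C\big(G(x,2r)+Q(x,2r)\big). \tag{2.7}$$
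The first inequality is immediate. For the second, test $n=f-\Delta c$ with a cutoff times $\varphi=E*(n1_{B_r(x)})$, and use $\|\varphi\|_{L^2(B_{2r}(x))}\le Cr\|\nabla\varphi\|_2$.

Finally, let $\mathcal T$ be a measure and $\mu$ a measure with positive continuous density. Since $B_t(x')\subset B_{2t}(x)$ when $|x-x'|<t$, Fubini's theorem gives
$$\int\frac{\mathcal T(B_t(x))}{\mu(B_{2t}(x))}\,d\mu(x)\le\mathcal T(\mathbb R^d). \tag{2.8}$$

## 3. Monotonicity and a linear bound

In this section $(n,c)$ is admissible.

**Lemma 1.** Let $u\ge1$, $0<s\le1$ and $\bar u=u+\log(1/s)$. Suppose that $\int_{B_2(x)}|\nabla c|^2\le u$ and that $Q(x,r)\le ur$ for $s\le r\le2$. Then, at the point $x$,
$$\sup_{[s,1]}(G+\Theta^2)+\int_s^1(\Theta^2+V)\frac{dr}r\le C\bar u. \tag{3.1}$$
Moreover, for $s\le r_1\le r_2\le1$,
$$\int_{r_1}^{r_2}(\Theta^2-2\Theta)\frac{dr}r\le W(r_2)-W(r_1)+C\sqrt{u\bar u\,r_2}. \tag{3.2}$$

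*Proof.* Multiply (2.6) by $x'-x$ and integrate over $B_r(x)$. This gives
$$rW'=v-2\Theta-\frac1{\sigma r^k}\int_{B_r(x)}(x'-x)\cdot F . \tag{3.3}$$
The last term is at most $C\sqrt{Q(G+\Theta)}$ in absolute value. Integrating $n=f-\Delta c$ over the same ball gives
$$\Theta\le\sqrt v+C\sqrt Q. \tag{3.4}$$

Let $Z=u+\sup_{[s,2]}G$. By (2.7), $\Theta^2\le CZ$ on $[s,1]$. Thus $rW'\ge\frac12v-2-C\sqrt{uZr}$ there. Integration from $r$ to $1$ yields
$$G(r)+\int_r^1v\,\frac{dt}t\le C\bar u+C\sqrt{uZ}.$$
Hence $Z\le C\bar u$ and $\int_s^1v\,dr/r\le C\bar u$. Now (3.1) follows from (3.4), the identity $rV'=d\,(v-V)$, and $V\le CG$. For (3.2), insert $v\ge\Theta^2-C\Theta\sqrt Q$ in (3.3). ∎

Let $n^*$ be the centred Hardy–Littlewood maximal function of $n$. Put $L=\log(1+n^*)$ and $r_*=e^{-L/2}$. We have $U(x)=\int_0^\infty\Theta(x,r)\,dr/r$ and $\Theta\le\min(r^2n^*,Cr^{-k})$. Therefore
$$\Theta(x,r_*)\le1,\qquad U(x)\le C+\int_{r_*}^1\Theta(x,r)\frac{dr}r. \tag{3.5}$$

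**Lemma 2.** If $A$ is a Borel set and $a=n(A)>0$, then
$$\int_AnL\le\int_An\log(1+n)+a\log\frac{C(1+H)}a .$$

*Proof.* The maximal inequality $|\{n^*>t\}|\le Ct^{-1}\int_{n>t/2}n$ (see [9, Chapter I]) gives $\int_{n^*>1}n^*\le C(1+H)$. So $\int n\frac{1+n^*}{1+n}\le C(1+H)$. Apply Jensen's inequality with the probability density $n1_A/a$. ∎

**Lemma 3.** Suppose that $u\ge100^d(1+D)$ and that $\int_{B_2(x)}|\nabla c|^2\le u$ for all $x$. Let
$$\mathcal B_u=\{x:\ Q(x,r)>ur^{3/2}\text{ for some }r>0\}.$$
Then
$$\int_{\mathcal B_u}nU\le CD\,(D/u)^{1/(4d)},\qquad\text{and}\qquad U\le\tfrac32L+Cu\ \text{ outside }\mathcal B_u .$$

*Proof.* For $x\in\mathcal B_u$, let $r$ be the supremum of the radii in the definition. Then $\int_{B_r(x)}q=ur^{d-5/2}$, so $r\le(D/u)^{1/d}\le1/100$. Lemma 1 applies at $x$ with $s=r$ and with $2u$ in place of $u$.

Split $n$ into its parts inside and outside $B_{10r}(x)$. By (2.7) and (3.1),
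$$\int_{B_{5r}(x)}nU\le P[n1_{B_{10r}(x)}]+Cn(B_{5r}(x))\int_{10r}^\infty\Theta(x,t)\frac{dt}t\le Cur^k\log^2\frac1r\le Cr^{1/4}\int_{B_r(x)}q .$$
Vitali's covering lemma gives the first assertion.

For $x\notin\mathcal B_u$, apply (3.2) on $[r_*,1]$ and use $\Theta^2-2\Theta\ge2\Theta-4$. With (3.5) this gives
$$2U-2L\le Cu+C\sqrt{u(u+L)}\le L+Cu.\qquad∎$$

**Lemma 4.** Let $u_0=1+D+\max(\mathcal E^+,0)$ and $\beta=1/(4d+1)$. Then
$$P+H+\|\nabla c\|_2^2\le Cu_0, \tag{3.6}$$
and for every Borel set $A$,
$$\int_AnU\le\tfrac32\int_An\log(1+n)+Cu_0\,n(A)^\beta. \tag{3.7}$$

*Proof.* By (2.5) and Sobolev's inequality for $\nabla w$,
$$\int_{B_2(x)}|\nabla c|^2\le C\big(1+P[n1_{B_3(x)}]+D\big)\le C\big(1+D+\sqrt{DP}\big).$$
Apply Lemma 3 with $u$ a large multiple of the right side, and then Lemma 2. We obtain
$$P\le\tfrac32H+C\log(2+H)+C(1+D+\sqrt{DP}).$$
Hence $P\le\frac74H+C(1+D)$. By (2.2), $H+\frac12\|\nabla w\|_2^2=\mathcal E^++\frac12P$, and (3.6) follows. For (3.7), use Lemmas 2 and 3 with $u=Cu_0\,n(A)^{\beta-1}$. ∎

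## 4. Two local lemmas

In this section $n>0$ and $c$ are arbitrary smooth functions, and
$$\mu=(n+u^{-1}|\nabla c|^2)\,dx .$$

**Lemma 5 (flatness).** Let $K$ be large in terms of $d$, let $0<\delta\le K^{-3}$, and let $u\ge\delta^{-2d}$. Assume:

1. $G(0,1)\ge u/K$, $G(0,6)\le Ku$, and $G(x,t)\le Ku$ for $x\in B_1$, $\delta\le t\le1$;
2. $N(0,6)\le K$ and $\int_{B_6}|F|\le1$;
3. $\int_{B_1}\big(N(x,6)+N(x,8\delta)\big)\,d\mu(x)\le K$.

Then there is an affine $k$-plane $\Gamma$ such that, for $0<\tau\le1$,
$$\int_{B_\tau}\operatorname{dist}(x,\Gamma)\,d\mu\le K^Cu^{-1/2}\big(\delta+\tau^2\mu(B_\tau)\big).$$

*Proof.* Write $a\lesssim b$ for $a\le K^Cb$. Note that $\mu(B_6)\lesssim1$.

*Step 1: choice of directions.* Let $\nu$ be the probability measure proportional to $|\nabla c|^21_{B_1}dx$. Then $\nu\le K\mu$.

Take $t=K^{-3}$. The part of $B_1$ within distance $t$ of a $(k-1)$-plane is covered by $Ct^{1-k}$ balls of radius $t$ centred in $B_1$. By assumption 1, its $\nu$-measure is at most $CK^2t\le\frac12$. So the eigenvalues $\lambda_1\ge\dots\ge\lambda_d$ of the covariance matrix of $\nu$ satisfy
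$$3\lambda_k\ge\lambda_k+\lambda_{k+1}+\lambda_{k+2}\ge t^2/2 .$$

Use orthogonal coordinates $x=(y,z)\in\mathbb R^2\times\mathbb R^k$, where the $z$-space is spanned by the first $k$ eigenvectors. For every $x'$,
$$\lambda_k|\nabla_zc(x')|^2\le\int\big((x'-x)\cdot\nabla c(x')\big)^2d\nu(x).$$
Integrate over $x'\in B_5$ and use assumptions 2 and 3. For $\mathcal T=(|\nabla_zc|^2+n+|F|)1_{B_5}dx$ we obtain
$$\mathcal T(\mathbb R^d)\lesssim1. \tag{4.1}$$

*Step 2: height bounds.* For $X=(t^2-|x|^2)_+(y,0)$ we have, in $B_t$,
$$S:\nabla X=(t^2-|x|^2)(2n-|\nabla_zc|^2)-2(y\cdot\nabla_yc)(x\cdot\nabla c)+|y|^2(|\nabla c|^2-2n).$$
Use (2.6) and $y\cdot\nabla_yc=x\cdot\nabla c-z\cdot\nabla_zc$, and translate the centre. Whenever $B_t(x)\subset B_5$, this gives
$$\int_{B_t(x)}|y'-y|^2|\nabla c(x')|^2dx'\le Ct^2\,\mathcal T(B_t(x))+Ct^dV(x,t). \tag{4.2}$$

Taking $x=0$ and $t=5$ gives the first estimate below. Taking then $x\in B_1$ and $t=2$ gives $|y|^2G(0,1)\lesssim1+V(x,6)$, and hence the second:
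$$\int_{B_5}|y|^2|\nabla c|^2\lesssim1,\qquad\int_{B_1}|y|^2d\mu\lesssim u^{-1}. \tag{4.3}$$

*Step 3: approximate harmonicity.* For functions $\Phi(y)$ and $\phi(z)$, the field
$$X=(\phi\nabla\Phi,\,-\Phi\nabla\phi)\quad\text{has symmetric gradient}\quad\phi\nabla^2\Phi\oplus(-\Phi\nabla^2\phi). \tag{4.4}$$
Therefore
$$S:\nabla X=\phi\,S_{yy}:\nabla^2\Phi-\Phi\,\nabla^2\phi(\nabla_zc,\nabla_zc)+\big(\tfrac12|\nabla c|^2-n\big)\Phi\Delta\phi .$$

Fix a cutoff $\chi(y)$ equal to $1$ for $|y|\le1$ and supported in $|y|<2$. Let $\Phi$ be $\chi$ times an affine function with coefficients bounded by $1$, and let $\phi\in C_c^\infty(\{|z|<4\})$. Since $\nabla^2\Phi=0$ for $|y|\le1$, (2.6), (4.1) and (4.3) give
$$\Big|\int|\nabla c|^2\,\Phi\,\Delta\phi\Big|\lesssim\|\phi\|_{C^2}. \tag{4.5}$$

*Step 4: a smooth graph.* Fix a smooth radial probability density $\varphi$ on $\mathbb R^k$, supported in $|z|<3$ and positive for $|z|\le2$. Put $\varphi_\delta=\delta^{-k}\varphi(\cdot/\delta)$. Then $\varphi-\varphi_\delta=\Delta\psi$ for a smooth radial $\psi$ supported in $|z|<3$, with $\|\psi\|_{C^2}\le C\delta^{-k}$. This follows from the formula $\psi'(s)=s^{1-k}\int_0^s(\varphi-\varphi_\delta)t^{k-1}dt$.

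For $|z|\le1$ set $h=b/a$, where
$$a(z)=\frac1u\int|\nabla c(x')|^2\chi(y')\varphi(z'-z)\,dx',\qquad b(z)=\frac1u\int|\nabla c(x')|^2\chi(y')\,y'\,\varphi(z'-z)\,dx' .$$
By assumption 1 and (4.3), we have $1/a\lesssim1$, $\|a\|_{C^2}\lesssim1$ and $\|b\|_{C^2}\lesssim u^{-1/2}$. So $\|h\|_{C^2}\lesssim u^{-1/2}$.

For $x=(y,z)\in B_1$, apply (4.5) with $\phi=\psi(\cdot-z)$ and with $\Phi(y')$ each component of $\chi(y')(y-y')$. We get
$$|y-h(z)|\lesssim\frac1u\int|\nabla c(x')|^2\chi(y')\,|y-y'|\,\varphi_\delta(z'-z)\,dx'+\frac1{u\delta^k}.$$
We integrate this over $B_1$ against $\mu$, and split the inner integral in two.

Where $|y-y'|>\delta$, use $|y-y'|\le2(|y|^2+|y'|^2)/\delta$. By (4.3), this part contributes $\lesssim u^{-1}\delta^{-k-1}$.

Where $|y-y'|\le\delta$, we have $x'\in B_{4\delta}(x)$. By Cauchy–Schwarz, assumption 1 and (4.2), this part contributes
$$\lesssim\delta u^{-1/2}\int_{B_1}\Big(\big(\delta^{-k}\mathcal T(B_{4\delta}(x))\big)^{1/2}+V(x,8\delta)^{1/2}\Big)d\mu .$$
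The second term has integral $\lesssim1$ by assumption 3. By Cauchy–Schwarz and (2.8), the square of the integral of the first term is at most
$$\mathcal T(\mathbb R^d)\int_{B_1}\delta^{-k}\mu(B_{8\delta}(x))\,d\mu\lesssim\int_{B_1}\big(K+\Theta(x,8\delta)\big)d\mu\lesssim1 .$$

Since $u^{1/2}\ge\delta^{-d}$, we conclude that $\int_{B_1}|y-h(z)|\,d\mu\lesssim\delta u^{-1/2}$. Take $\Gamma$ to be the tangent plane to the graph of $h$ at $z=0$. Taylor's formula finishes the proof. ∎

**Lemma 6 (the $8\pi$ bound).** Let $K\ge1$ and $u^{-1/2}\le\kappa\le1$. Suppose that, for some affine $k$-plane $\Gamma$,
$$\mu(B_{12})\le K,\qquad\int_{B_{12}}q\le u^{-1},\qquad\int_{B_{12}}\operatorname{dist}(x,\Gamma)\,d\mu\le\kappa u^{-1/2}.$$
Then $\Theta(0,1)\le4+CK^2\kappa^{1/d}$.

*Proof.* Put $\rho=u^{-1/2}$ and $\eta=\kappa^{1/d}$. We may assume $n(B_1)\ge1$, so that $\operatorname{dist}(0,\Gamma)\le2$. Move the origin to the nearest point of $\Gamma$, and choose coordinates with $\Gamma=\{y=0\}$. Then
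$$\int_{B_{10}}|y|\,n\le\kappa\rho,\qquad b:=\int_{B_{10}}|y|\,|\nabla c|^2\le\kappa/\rho .$$

Let $\phi(z)$ be a radially nonincreasing cutoff, equal to $1$ for $|z|\le1$ and to $0$ for $|z|\ge1+\eta$, with $|\nabla^j\phi|\le C\eta^{-j}$ for $j=1,2$. Put
$$\nu=n\,\phi(z)1_{\{|y|\le\rho\}},\qquad m=\int\nu\le K .$$
The original unit ball has mass at most $m+\kappa$. So it suffices to prove $m\le4\sigma+CK^2\eta$. We do this by estimating from both sides the quantity
$$\mathcal I[\nu]=\frac1{2\sigma}\iint\nu(x)\nu(x')\frac{|y-y'|^2}{|x-x'|^d}.$$

*Step 1: the local potential.* Write $c=\tilde U+\tilde w+h$, where $\tilde U=E*(n1_{B_{10}})$, $\tilde w=-E*(f1_{B_{10}})$, and $h$ is harmonic in $B_{10}$. We have $\|\nabla^2\tilde w\|_2\le\rho$ and $\|\tilde U\|_{W^{1,1}(B_{10})}\le CK$. Since $|y|^{-1}$ is locally integrable, $\|\nabla c\|_{L^1(B_{10})}\le C\sqrt b$. Consequently
$$\sup_{B_9}|\nabla h|\le C(\sqrt b+K),\qquad\int_{B_9}|y|\,|\nabla\tilde U|^2\le C(b+K^2).$$

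By Poincaré's inequality, the integral of $\tilde U^2$ over $\{5<|y|<6,\ |z|<5\}$ is at most $C(b+K^2)$. Compactly supported functions on $\mathbb R^2$ satisfy $\int\zeta^2dy\le\int|y|^2|\nabla\zeta|^2dy$. Applying this on each slice to a cutoff of $\tilde U$ gives $\int_{B_5}\tilde U^2\le C(b+K^2)$.

Let $\psi\in C_c^\infty(B_5)$ be a cutoff equal to $1$ on $B_4$. Since $\Delta(\psi|y|)\ge-C$,
$$\int_{B_4}|y|\,n\tilde U\le\int\psi|y|\,|\nabla\tilde U|^2-\frac12\int\tilde U^2\Delta(\psi|y|)\le C(b+K^2). \tag{4.6}$$
Also, (2.1) and (2.7) give $\int_{B_3}n|\nabla\tilde w|\le C\sqrt{Ku}\,\rho\le CK$. Therefore
$$\int_{B_3}\big(\sqrt n\,|g|+n|\nabla\tilde w|+n|\nabla h|\big)\le C(b+K^2). \tag{4.7}$$

*Step 2: upper bound.* Take $X$ as in (4.4), with the present $\phi$ and with $\Phi=\chi\Phi_0$. Here $\Phi_0$ is the convex function equal to $|y|^2/2$ for $|y|\le\rho$ and to $\rho|y|-\rho^2/2$ elsewhere. Then $X$ is Lipschitz and supported in $B_3$, and
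$$|X|\le C\rho/\eta,\qquad\int n\operatorname{div}X\le2m+\kappa+CK\rho\eta^{-2}.$$

Let $\Pi$ be the projection on the $y$-plane. The symmetric gradient of $X$ is at least
$$\phi\,1_{\{|y|<\rho\}}\Pi-C\rho\eta^{-2}|y|\,\mathrm{Id}.$$
On the segment from $z$ to $z'$ we have $\phi\ge\phi(z)\phi(z')$. So, for almost every pair $x,x'$,
$$(X(x)-X(x'))\cdot(x-x')\ge\phi(z)\phi(z')1_{\{|y|,|y'|\le\rho\}}|y-y'|^2-C\rho\eta^{-2}(|y|+|y'|)|x-x'|^2 .$$
The error term can be omitted when both points lie outside $B_3$. Apply (2.3) to $n1_{B_{10}}$. Pairs with one point in $B_3$ and the other outside $B_4$ have a bounded kernel, so
$$\mathcal I[\nu]\le-\int nX\cdot\nabla\tilde U+C\rho\eta^{-2}\Big(\int_{B_4}|y|\,n\tilde U+K^2\Big).$$

Now insert $n\nabla\tilde U=\nabla n-\sqrt n\,g-n\nabla\tilde w-n\nabla h$ and use (4.6) and (4.7). Since $\rho\le\kappa$, $\rho b\le\kappa$ and $\kappa\le\eta^3$, we obtain
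$$\mathcal I[\nu]\le2m+\kappa+C\rho\eta^{-2}(b+K^2)\le2m+CK^2\eta. \tag{4.8}$$

*Step 3: lower bound.* Use (2.3) with $X=(y,0)$ on the support of $\nu$, and integrate by parts. This gives $\mathcal I[\nu]=\int|\nabla_zE*\nu|^2$. Hence $\mathcal I[\nu]\ge\mathcal I[\tilde\nu]$, where $\tilde\nu$ is the convolution of $\nu$ with $\varphi_\eta$ in the variable $z$.

The function $\tilde\nu$ has mass $m$, is supported in $\{|y|\le\rho,\ |z|\le1+4\eta\}$, and satisfies
$$\int\sup_z|\nabla_z\tilde\nu(y,z)|\,dy\le Cm\eta^{-k-1}.$$
Let $\omega_k$ be the volume of the unit ball of $\mathbb R^k$. For $s>0$,
$$\int_{\mathbb R^k}\frac{s^2\,dz}{(s^2+|z|^2)^{d/2}}=\omega_k,\qquad\int_{\mathbb R^k}\frac{s^2|z|\,dz}{(s^2+|z|^2)^{d/2}}=Cs .$$
Use these with $s=|y-y'|\le2\rho$ to replace $\tilde\nu(y',z')$ by $\tilde\nu(y',z)$ in $\mathcal I[\tilde\nu]$. By Cauchy–Schwarz in $z$ and $\rho\le\eta^{k+2}$,
$$\mathcal I[\nu]\ge\frac{\omega_k}{2\sigma}\int\Big(\int\tilde\nu\,dy\Big)^2dz-C\rho m^2\eta^{-k-1}\ge\frac{m^2}{2\sigma(1+4\eta)^k}-CK^2\eta .$$
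With (4.8), this gives $m^2\le4\sigma m+CK^2\eta$. Hence $m\le4\sigma+CK^2\eta$. ∎

## 5. Proof of Theorem 3

**Proposition 7.** There is $\gamma=\gamma(d)\in(0,\frac1{10})$ with the following property. Let $(n,c)$ be admissible, let $u\ge\max\big(100^d(1+D),\|\nabla c\|_2^2\big)$ be large in terms of $d$, and put $\Lambda=u^\gamma$. Then the set
$$A=\{x\notin\mathcal B_u:\ U(x)-2L(x)\ge u/\Lambda\}$$
satisfies $n(A)\le1/\Lambda$.

*Proof.* Let $p=p(d)\ge1$ be a number to be fixed at the end. Set
$$\gamma=\frac1{14pd^2},\qquad K=\Lambda^7,\qquad\tau=K^{-p},\qquad\delta=\tau^d,$$
so that $u=\delta^{-2d}$. The constants $C,C_1,C_2$ below do not depend on $p$. The measure $\mu=(n+u^{-1}|\nabla c|^2)dx$ has mass at most $2$. Suppose, for contradiction, that $n(A)>1/\Lambda$.

*Step 1: many scales have density above $4$.* Let $x\in A$. Lemma 3 gives $L(x)\le C_1u$, where we take $C_1\ge2$. Lemma 1 applies at $x$ with $s=s_0:=e^{-C_1u}$ and $\bar u\le Cu$. Note that $r_*(x)\ge\sqrt{s_0}$.

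Put $\Psi(r)=\int_{r_*}^r(\Theta-4)\,dt/t$. By (3.5), $\Psi(1)\ge u/\Lambda-C$. By (3.1), radii above $u^{-4}$ contribute at most $C\sqrt u\log u$. So $r_*<u^{-4}$ and $\Psi(u^{-4})\ge3u/(4\Lambda)$.

Let $r^\sharp$ be the largest radius in $[r_*,u^{-4}]$ at which $\Psi=u/(4\Lambda)$. Since $\Theta-4\le\Theta^2-2\Theta$ and $W(r_*)\ge-1$, (3.2) gives
$$W(r)\ge\Psi(r)-2\ge u/(5\Lambda)\qquad\text{for }r^\sharp\le r\le u^{-4}.$$

The integral of $(\Theta-4)\,dr/r$ over $[r^\sharp,u^{-4}]$ is at least $u/(2\Lambda)$. Radii with $\Theta<4+\Lambda^{-2}$ contribute at most $C_1u\Lambda^{-2}$. By Cauchy–Schwarz and (3.1), the other radii have $dr/r$-measure at least $u/(C\Lambda^2)$. Thus the set
$$\mathcal S=\Big\{(x,r):\ x\in A,\ \ \sqrt{s_0}\le r\le u^{-4},\ \ \Theta(x,r)\ge4+\Lambda^{-2},\ \ W(x,r)\ge\frac u{5\Lambda}\Big\}$$
has measure at least $u/(C\Lambda^3)$ with respect to $d\mu\,dr/r$.

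*Step 2: selection of a point and a scale.* Call $(x,t)$ *regular* if $s_0\le t\le1$ and $Q(x,t')\le2^dut'$ for all $t'\in[t,2]$. Let $\tilde N=N$ at regular pairs and $\tilde N=0$ elsewhere. By Lemma 1, $G\le Cu$ at regular pairs, and
$$\int_0^\infty\tilde N(x,t)\frac{dt}t\le Cu\qquad\text{for every }x. \tag{5.1}$$

For $(x_0,r)\in\mathcal S$ put $R=12r/\tau$. Then $R\le ur\le u^{-3}$ and $\delta R\ge s_0$. If $x\in B_R(x_0)$ and $\delta R\le t\le2$, then
$$\int_{B_t(x)}q\le u(t+R)^{d-5/2}\le2^dut^{d-3}.$$
The first inequality holds because $x_0\notin\mathcal B_u$. The second uses $R^{1/2}\le\delta^d$ when $t\le R$. So $(x,t)$ is regular for all $x\in B_R(x_0)$ and $t\in[\delta R,1]$.

Consider the function of $(x_0,r)$ given by
$$\tilde N(x_0,12r)+\tilde N(x_0,6R)+\frac1{\mu(B_{2R}(x_0))}\int_{B_R(x_0)}\big(\tilde N(x,6R)+\tilde N(x,8\delta R)\big)d\mu(x).$$
By (5.1), (2.8) and the dilation invariance of $dr/r$, its integral against $d\mu(x_0)\,dr/r$ is at most $Cu$. So it is at most $C\Lambda^3$ at some $(x_0,r)\in\mathcal S$. For this pair,
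$$N(x_0,6R)\le C\Lambda^3,\qquad\mu(B_{12r}(x_0))\le C\Lambda^3r^k,$$
$$\int_{B_R(x_0)}\big(N(x,6R)+N(x,8\delta R)\big)d\mu\le C\Lambda^6R^k .$$

*Step 3: contradiction.* Since $\Theta^2-2\Theta\ge-1$, (3.2) gives $W(x_0,R)\ge W(x_0,r)-\log u-1$. Hence $G(x_0,R)\ge u/K$.

Rescale $B_R(x_0)$ to $B_1$. In these units $\int_{B_6}|F|\le Cu\sqrt R\le1$, and all hypotheses of Lemma 5 hold. The lemma gives a plane $\Gamma$ with
$$\int_{B_\tau}\operatorname{dist}(x,\Gamma)\,d\mu\le K^Cu^{-1/2}\tau^d .$$

Rescale again, so that the original ball $B_r(x_0)$ becomes $B_1$. The last integral is multiplied by $(12/\tau)^{k+1}$. Thus, for some $C_2\ge0$,
$$\mu(B_{12})\le K,\qquad\int_{B_{12}}q\le Cur\le u^{-1},\qquad\int_{B_{12}}\operatorname{dist}(x,\Gamma)\,d\mu\le K^{C_2}\tau\,u^{-1/2}.$$
Fix $p=C_2+4d$. Lemma 6, with $\kappa=K^{-4d}$, gives $\Theta(x_0,r)\le4+CK^{-2}<4+\Lambda^{-2}$. This contradicts $(x_0,r)\in\mathcal S$. ∎

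**Proof of Theorem 3.** We may assume $\mathcal E^+\le0$. Define $u$ by $u^{1-\gamma/2}=C_3(1+D)$, with $C_3$ large. By (3.6), Lemma 3 and Proposition 7 apply. Lemma 3 shows that $U-2L\le Cu$ on $A$.

Use (2.2) and Lemma 2, and split $\mathbb R^d$ into $\mathcal B_u$, $A$ and the rest:
$$-2\mathcal E^+\le\int n(U-2L)+C\log(2+D)\le CD\,u^{-\gamma/(8d)}+Cu^{1-\gamma}+C\log(2+D).$$
Since $u\ge1+D$ and $u^{1-\gamma}=C_3(1+D)u^{-\gamma/2}$, the theorem holds with $\theta=1-\gamma/(8d)$. ∎

## 6. Proof of Theorem 1

The scaling $(\lambda^2n(\lambda x,\lambda^2t),\,c(\lambda x,\lambda^2t))$ with $\lambda^k=M$ preserves $\varepsilon$. It replaces $(M,\alpha,I,\mathcal E)$ by $(1,\ \lambda^2\alpha,\ \lambda^{-d}I,\ \mathcal E/M+2\log\lambda)$. So in both Theorems 1 and 2 we may assume $M=1$.

For a Borel set $A$ with $a=n(A)>0$, we have
$$\int_An\log(1+1/n)\le\tfrac d2\,a\log(1+I)+Ca\log(e/a). \tag{6.1}$$
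Indeed, put $\psi=e^{-a|x|^2/(1+I)}$. Since $1+1/n\le(1+\psi/n)/\psi$, Jensen's inequality bounds the left side by $a+a\log(1+a^{-1}\int\psi)$.

In the rest of this section, constants may also depend on $\varepsilon$ and $\alpha$. At almost every time the solution is admissible, and $f=\varepsilon\partial_tc+\alpha c$. So $D\le C(\mathcal D+\alpha\|c\|_2^2)$.

Let $Y=-\mathcal E-\frac d2\log(1+I)$. By (6.1), Theorem 3 and $\theta<1$,
$$Y\le C-\mathcal E^+-\tfrac\alpha2\|c\|_2^2\le C(1+\mathcal D)^\theta .$$
By (1.1), $Y'\ge\mathcal D-\frac d2\sqrt{\mathcal D}$. Hence there is $Y_*>1$ such that $Y'\ge C^{-1}Y^{1/\theta}$ almost everywhere on $\{Y\ge Y_*-1\}$. Integration gives the bound on $T_{\max}$.

For density, fix $0\le\varphi\in C_c^\infty(\mathbb R^d)$ with integral $1$, and $s\in(0,1)$. Consider the data
$$\big((1-s)n_0+s\lambda^{-d}\varphi(x/\lambda),\ \ c_0+s\lambda^{-k/2}\varphi(x/\lambda)\big),\qquad0<\lambda\le1 .$$
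They lie within $O(s)$ of $(n_0,c_0)$ in $L^1\times H^1$, and their second moments are bounded. Since $c_0$ is bounded, their energy is at most
$$O\big(1+\log(1/\lambda)\big)-s^2\lambda^{-k/2}\|\varphi\|_2^2 .$$
This tends to $-\infty$ as $\lambda\to0$. ∎

## 7. Proof of Theorem 2

Here $\alpha=0$ and $M=1$. For an admissible pair with $I<\infty$ put
$$\mathcal F=\mathcal E+\tfrac d2\log I,\qquad J=-\int\sqrt n\,g\cdot x,\qquad\mathcal D=\|g\|_2^2+\varepsilon^{-1}\|f\|_2^2 .$$
Up to a factor, $\mathcal F$ is the corrected energy of [2]. The hypothesis of the theorem reads $\mathcal F(0)<\frac d2\log K_*$. We always have $J\le\sqrt{I\mathcal D}$, and along solutions
$$I\mathcal F'=d\,J-I\mathcal D. \tag{7.1}$$

**Lemma 8.** On a family of admissible pairs on which $\mathcal F$ and $ID$ are bounded above, $I$ is bounded away from zero.

*Proof.* Suppose $I\to0$ along a sequence. By (6.1), $\mathcal E^+\le O(\log(1/I))$. So $u_0=O(1/I)$, and $P=O(1/I)$ by (3.6).

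Put $r=I^{1/(2d)}$, so that $r\to0$ and $n(B_r^c)\to0$. By (2.5),
$$\int_{B_r}nU\le P[n1_{B_{2r}}]+Cr^{-k}=o(1/I).$$
By (3.7) and (2.2),
$$\int_{B_r^c}nU\le\tfrac32H+o(1/I)\le\tfrac34P+o(1/I).$$
Hence $P=o(1/I)$.

The ball of radius $\sqrt{2I}$ carries mass at least $\frac12$. Applying (2.5) to it gives $I^{-k/2}\le O(1+\sqrt P)=o(I^{-1/2})$. This is impossible because $k\ge1$. ∎

**Proof of (a).** We have $D\le\max(1,\varepsilon)\mathcal D$. So Lemma 8 gives $I_1=I_1(d,\varepsilon)>0$ such that $\mathcal F\le0$ and $I\le I_1$ imply $I\mathcal D\ge4d^2$. In that case $\mathcal F'<0$, by (7.1).

Define $K_*$ by $\frac d2\log K_*=-Y_*-\frac d2\log(1+1/I_1)$, and suppose $T_{\max}=\infty$. By Section 6, $Y(t)<Y_*$ for all $t$. Since $\mathcal F=-Y-\frac d2\log(1+1/I)$, the inequality $\mathcal F<\frac d2\log K_*$ forces $I<I_1$. This inequality therefore persists for all time.

Then $\mathcal D\ge4d^2/I_1$ almost everywhere. So $\mathcal E\to-\infty$ and $Y\to\infty$, a contradiction. ∎

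Put $\mathcal F_*=\frac d2\log K_2(d)$.

**Lemma 9.** There is $\xi=\xi(d)>0$ such that, if $\varepsilon\le\xi$, every admissible pair with $I<\infty$ and $\mathcal F\le\mathcal F_*+\xi$ satisfies
$$d\,J-I\mathcal D\le-\xi(1+I\mathcal D).$$

*Proof.* Otherwise there is a sequence along which
$$\varepsilon\to0,\qquad\mathcal F\le\mathcal F_*+o(1),\qquad d\,J-I\mathcal D\ge-o(1)(1+I\mathcal D).$$
Since $J\le\sqrt{I\mathcal D}$, the quantity $I\mathcal D$ is bounded. By Lemma 8, $I$ is bounded below. By (6.1) and (3.6), $u_0$ and $P$ are bounded. Constants below are uniform along the sequence.

*Step 1: the density is almost Gaussian.* Let $\mathcal G_I=(2\pi I/d)^{-d/2}e^{-d|x|^2/(2I)}$ and $\mathcal H=\int n\log(n/\mathcal G_I)\ge0$. From $\mathcal E\ge\int n\log n-P/2$ we get $\mathcal F-\mathcal F_*\ge\mathcal H-P/2+d/k$. Thus
$$d-\tfrac k2P\le-k\mathcal H+o(1). \tag{7.2}$$

Since $n\log(n/\mathcal G_I)-n+\mathcal G_I\ge0$, every Borel set $A$ satisfies $\mathcal H\ge\int_A(n\log(n/\mathcal G_I)-n)$. Put $I_A=\int_A|x|^2n$. By (6.1) and (3.7),
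$$\tfrac23\int_AnU+\frac{d\,I_A}{2I}\le\mathcal H+C\,n(A)^\beta. \tag{7.3}$$

Take $R=\varepsilon^{-1/4}\sqrt I$ and $A=\{|x|>R/2\}$. Then $R\to\infty$, $n(A)\to0$ and $R\|f\|_2\to0$. Also $P[n1_{B_R}]\ge P-\int_AnU-CR^{-k}$. So (2.4) gives
$$J\le d-\tfrac k2P+\tfrac k2\int_AnU+\sqrt{I_A\mathcal D}+o(1).$$
Use $\sqrt{I_A\mathcal D}\le\frac{3d}8\,I_A/I+\frac2{3d}I\mathcal D$, together with (7.2) and (7.3). We obtain
$$d\,J-I\mathcal D\le-\tfrac{dk}4\mathcal H-\tfrac13I\mathcal D+o(1).$$
Hence $\mathcal H\to0$ and $I\mathcal D\to0$.

*Step 2: a Gaussian is not stationary.* By Pinsker's inequality, $\hat n=I^{d/2}n(\sqrt I\,\cdot)$ converges to $\mathcal G_1$ in $L^1$. Along a subsequence, $\lambda:=I^{-k/2}\to\lambda_\infty\in[0,\infty)$.

For $X\in C_c^\infty$, test $\nabla n-n\nabla U=\sqrt n\,g+n\nabla w$ with $\sqrt I\,X(\cdot/\sqrt I)$. By (2.1) and (2.3),
$$\int\hat n\operatorname{div}X-\frac\lambda{2\sigma}\iint\hat n(x)\hat n(x')\frac{(X(x)-X(x'))\cdot(x-x')}{|x-x'|^d}\to0 .$$

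To control the region $|x-x'|<\ell$, let $U_\ell=\lambda(E1_{B_\ell})*\hat n$. Then $U_\ell\le U(\sqrt I\,\cdot)$ and $\|U_\ell\|_1\le C\ell^2$. The set $\{U_\ell>\ell\}$ has Lebesgue measure at most $C\ell$, and hence $\hat n$-measure at most $C\ell+o(1)$. By (7.3),
$$\int\hat n\,U_\ell\le\ell+C\ell^\beta+o(1).$$

We may therefore pass to the limit, first along the sequence and then as $\ell\to0$. The result is $\nabla\log\mathcal G_1=\lambda_\infty\nabla E*\mathcal G_1$. The left side is unbounded and the right side is bounded, a contradiction. ∎

**Proof of (b).** Take $\varepsilon_0=\xi$ and $K_*=K_2(d)e^{2\xi/d}$. By Lemma 9 and (7.1), the inequality $\mathcal F<\mathcal F_*+\xi$ persists. Using (1.1), we get
$$\mathcal F'\le-\xi\big(I^{-1}+\mathcal D\big)\le-\xi\,|(\log I)'| .$$
Suppose $T_{\max}=\infty$. By part (a), applied from each time, $\mathcal F$ is bounded below. Hence $\log I$ is bounded. But then $\mathcal F'\le-\xi/\sup I<0$ for almost all $t$, a contradiction. ∎
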